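\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Cb}{\mathbf C}
\newcommand{\Gb}{\mathbf G}
\newcommand{\Hb}{\mathbf H}
\newcommand{\Jb}{\mathbf J}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\Sb}{\mathbf S}
\newcommand{\Tb}{\mathbf T}
\newcommand{\Wb}{\mathbf W}
\newcommand{\vb}{\mathbf v}
\newcommand{\GF}{\mathfrak G}
\newcommand{\HF}{\mathfrak H}
\newcommand{\MF}{\mathfrak M}
\newcommand{\XF}{\mathfrak X}
\newcommand{\dF}{\mathfrak d}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ds}{\mathsf D}
\newcommand{\ts}{\mathsf t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
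\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cp}{Cap}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Splitting of Landau levels]{Splitting of Landau levels by compactly supported perturbations of variable sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero real compactly supported perturbation of the Landau Hamiltonian in the plane splits infinitely many eigenvalues off every Landau level. The perturbation may be a potential in $L_p$, $p>1$, or a signed measure satisfying an upper Ahlfors condition. Nothing is assumed about its sign or size. When the sign of the perturbation is determined near the outer boundary of its support, we also find the eigenvalue asymptotics on each side of the level. The coefficients are the harmonic measures, seen from infinity, of the supports of the positive and negative parts.
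\end{abstract}
\maketitle

\section{Introduction}

\subsection{Perturbed Landau levels}
Let $\Hb_0=(-i\nabla-A)^2$, $A=\frac B2(-x_2,x_1)$, be the Schr\"odinger operator in $L_2(\R^2)$ with constant magnetic field $B>0$. Its spectrum consists of the Landau levels $\Lambda_q=B(2q+1)$, $q=0,1,\dots$, which are eigenvalues of infinite multiplicity. Suppose that $V$ is a real potential decaying at infinity, and set
\begin{equation*}
\Hb=\Hb_0+V .
\end{equation*}
The eigenvalues of $\Hb$ can accumulate only at the points $\Lambda_q$. Those lying near a given level, and different from it, form its \emph{cluster}. We denote by $N_+(\lambda)$, resp.\ $N_-(\lambda)$, the number of eigenvalues in the cluster lying above $\Lambda_q+\lambda$, resp.\ below $\Lambda_q-\lambda$.

For potentials with power-like decay, the behavior of these functions as $\lambda\to+0$ is quasi-classical, see \cite{Raikov}. Compactly supported potentials behave differently. G.~Raikov and S.~Warzel \cite{RW}, and M.~Melgaard and G.~Rozenblum \cite{MR}, proved that if such a bounded $V$ is nonnegative, and is separated from zero on an open set, then
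\begin{equation}\label{RW}
N_+(\lambda)\sim\varphi(\lambda):=\frac{|\log\lambda|}{\log|\log\lambda|},\qquad\lambda\to+0 .
\end{equation}
N.~Filonov and A.~Pushnitski \cite{FP} found a refinement involving the logarithmic capacity of $\supp V$. Similar formulas are known for obstacles \cite{PR1} and for $\delta$-potentials on curves \cite{BEHL}. The related question whether $\Lambda_q$ remains an eigenvalue is studied in \cite{KR}, \cite{BHLR}.

These asymptotic formulas concern perturbations of one sign. For a compactly supported perturbation of variable sign, two questions arise.
\begin{itemize}
\item[(A)] Is the cluster infinite for every $V\ne0$ and every $q$?
\item[(B)] How are its eigenvalues shared between the two sides of $\Lambda_q$?
\end{itemize}

To the first order in $V$, the cluster is described by the Toeplitz operator $\Pb V\Pb$, where $\Pb$ is the projection onto the $q$-th Landau subspace. For this operator the answer to (A) is positive, by D.~Luecking's finite rank theorem \cite{Lue} and its extension to distributions \cite{AR}. This does not answer (A) for $\Hb$. The eigenvalues in question are superexponentially small, and for an oscillating $V$ nothing prevents the terms of higher order from competing with the first one. The usual comparison of $\Hb$ with the Toeplitz operators having symbols $V\pm\varepsilon|V|$, see \cite{RW}, does not exclude a complete cancellation.

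The work closest to ours is the paper by A.~Pushnitski and G.~Rozenblum \cite{PR2}. They showed that the answer to (B) depends on the mutual position of the supports of $V_+$ and $V_-$, and computed the asymptotics for a class of examples. To the best of our knowledge, in general both questions have remained open, (A) even for $V\in C_0^\infty$.

\subsection{Perturbations of variable sign}
In this paper we give a complete answer to (A). We admit perturbations $V\mu$, where $\mu$ is a compactly supported measure, possibly singular, and $V$ is a real weight. The only requirement is that $|V|\mu$ gives mass $O(\rho^d)$ to discs of radius $\rho$, for some $d>0$. Theorem \ref{thm.split} states that
\begin{equation*}
V\mu\ne0\quad\Longrightarrow\quad N_+(\lambda)+N_-(\lambda)\to\infty\ \text{ as }\lambda\to+0,\ \text{ for every }q .
\end{equation*}
This covers potentials in $L_p$, $p>1$, as well as $\delta$-potentials of variable sign on curves and on fractal sets.

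Question (B) is treated in Theorem \ref{thm.as}. Let $\Sigma_\pm=\supp(V_\pm\mu)$, and let $\omega$ be the equilibrium measure of $\Sigma_+\cup\Sigma_-$, that is, the harmonic measure with pole at infinity. If $\omega(\Sigma_+\cap\Sigma_-)=0$ and a mild capacity condition holds, then
\begin{equation}\label{intro.as}
\lim_{\lambda\to+0}N_\pm(\lambda)/\varphi(\lambda)=\omega(\Sigma_\pm).
\end{equation}
Thus the proportion in which the level splits does not depend on $q$, on $B$, or on the magnitudes of $V_+$ and $V_-$. Example \ref{exa.rings} shows that the limit may fail to exist when $\omega(\Sigma_+\cap\Sigma_-)>0$.

Our starting point is the treatment of resolvent differences by G.~Rozenblum in \cite{Roz}. There, the perturbed resolvent is expressed through a Birman--Schwinger operator which passes through the $L_2$ space of the perturbing measure. The resolvent difference is then the sum of a term linear in the weight and a remainder containing an additional compact factor. In Section \ref{sec.formula} we carry this construction over to a neighborhood of an eigenvalue of infinite multiplicity. Together with some potential theory, it gives \eqref{intro.as}, see Section \ref{sec.as}.

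For (A), compactness of the remainder is not sufficient. We therefore make the remainder small: in the Birman--Schwinger operator we replace the resolvent by a Green function adapted to the weight $e^{kz}$, with large $k\in\C$. This function is constructed in Section \ref{sec.green}. In Section \ref{sec.split} we show that a finite cluster forces the equation $\Hb u=\Lambda_qu$ to have solutions equal to $e^{kz}$ times a polynomial in $k$. The existence of such solutions makes the potential real analytic outside a discrete set, and hence zero.

Several ideas here come from other subjects. Green functions with exponential weights were introduced by L.~Faddeev \cite{Fad}. Differentiation in $\bar k$, followed by Liouville's theorem, is a standard tool of two-dimensional inverse scattering, see, e.g., \cite{GN}. Determinants were used in the finite rank problem in \cite{Lue}. Our determinant and our solutions are analogues of the $\tau$-function and the Baker function in \cite{SW}. Solutions polynomial in $k$ correspond to a terminating chain of Laplace transformations, cf.\ \cite{NV}.

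We consider only the plane and only electric perturbations. For perturbations not covered by Section \ref{sec.as}, we prove that the cluster is infinite, but we obtain no lower bound for the growth of $N_++N_-$.

\section{The perturbation formula and the spectrum in a cluster}\label{sec.formula}

\subsection{The Landau operator}
We write $z=x_1+ix_2$, $\partial=\partial/\partial z$, $\db=\partial/\partial\bar z$, and denote the Lebesgue measure by $dX$. A dilation, followed by the conjugation with $e^{-|z|^2/2}$, transforms $\Hb_0$ into $B(2\Nc+1)$, where
\begin{equation*}
\Nc=(\bar z-\partial)\db\quad\text{in}\quad\HF=L_2(\C,e^{-|z|^2}dX).
\end{equation*}
Our statements are invariant under this transformation, so from now on we work with $\Nc$. Its quadratic form is $\|\db u\|^2_\HF$, its form domain is contained in $H^1_{\mathrm{loc}}$, and its eigenvalues are $0,1,2,\dots$.

We fix an eigenvalue $q$ and denote by $\Lc$ and $\Pb$ the eigenspace and the projection onto it. The following facts are standard, see, e.g., \cite{FP}. The space $\Lc$ consists of the functions
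\begin{equation*}
\Ds f:=(\partial-\bar z)^qf,\qquad f\in\HF\ \text{ entire},
\end{equation*}
and $\|\Ds f\|^2_\HF=q!\,\|f\|_\HF^2$. The relation $[\db,\bar z-\partial]=1$ gives
\begin{gather}
\db^q\Ds f=(-1)^qq!\,f\quad\text{for holomorphic }f,\label{lad1}\\
\db^q(\Nc-q)=(\bar z-\partial)\db^{q+1},\qquad(\bar z-\partial)^q\db^q=\prod_{j=0}^{q-1}(\Nc-j).\label{lad2}
\end{gather}

\subsection{Perturbations by measures}
Let $\mu$ be a finite Borel measure with compact support, and let $V\in L_{1,\mu}$ be real. We set $\nu=|V|\mu$, $U=\sgn V$, $\Sigma=\supp\nu$. Throughout the paper we suppose that for some $d\in(0,2]$
\begin{equation}\label{Ahl}
\nu(\{w:|w-z|<\rho\})\le C\rho^d,\qquad z\in\C,\ \rho>0 .
\end{equation}
By the H\"older inequality, this holds if $\mu$ satisfies a condition of the same form and $V\in L_{p,\mu}$, $p>1$.

Let $\GF=L_2(\Sigma,e^{-|z|^2}\nu)$, and let $\gamma$ denote the restriction of functions to $\Sigma$. The kernel of $(1-\Delta)^{-1}$ has a logarithmic singularity, so by \eqref{Ahl} it defines a Hilbert--Schmidt operator in $L_2(\nu)$. Therefore $\gamma$ extends from continuous functions to a compact operator $H^1(\R^2)\to\GF$. Consequently, for $\Ab=\Nc+\tau$, $\tau>0$, the operators
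\begin{equation*}
\Qb=\gamma\Ab^{-\frac12}:\HF\to\GF,\qquad\Tb=\Qb^*U\Qb
\end{equation*}
are compact, and their norms tend to zero as $\tau\to\infty$. We fix $\tau$ so that $\|\Tb\|<1$. The form
\begin{equation*}
\|\db u\|_\HF^2+\int V|u|^2e^{-|z|^2}d\mu=\|\db u\|_\HF^2+(U\gamma u,\gamma u)_\GF
\end{equation*}
is then closed and semibounded on the form domain of $\Nc$. It defines the perturbed operator, which we again denote by $\Hb$. As in \cite[Sect.~2]{Roz}, we have $\Hb+\tau=\Ab^{\frac12}(1+\Tb)\Ab^{\frac12}$.

For $\zeta$ outside the spectra of $\Nc$ and $\Hb$, put
\begin{equation*}
\Sb_0=(1-(\zeta+\tau)\Ab^{-1})^{-1},\qquad\Sb=(\Sb_0^{-1}+\Tb)^{-1}.
\end{equation*}
Then $(\Hb-\zeta)^{-1}=\Ab^{-\frac12}\Sb\Ab^{-\frac12}$. The identity $\Sb=\Sb_0-\Sb_0\Tb\Sb_0+\Sb_0\Tb\Sb\Tb\Sb_0$ gives
\begin{equation}\label{resdiff}
(\Nc-\zeta)^{-1}-(\Hb-\zeta)^{-1}=\Ab^{-\frac12}\Sb_0\Qb^*\bigl(U+\Cb(\zeta)\bigr)\Qb\Sb_0\Ab^{-\frac12},
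\end{equation}
where $\Cb(\zeta)=-U\Qb\Sb\Qb^*U$ is compact in $\GF$. In particular, the resolvent difference is compact, so $\Hb$ and $\Nc$ have the same essential spectrum.

\subsection{The effective operator}
Fix $\delta\in(0,\frac12]$ such that $q\pm\delta$ are not in the spectrum of $\Hb$. Let $N_\pm(\lambda)$ be the number of eigenvalues $E$ of $\Hb$, counted with multiplicity, such that $\lambda<\pm(E-q)<\delta$. A different choice of $\delta$ changes $N_\pm$ by a bounded function. Let $\Pb'$ be the spectral projection of $\Hb$ for $(q-\delta,q+\delta)$. We introduce the self-adjoint operator
\begin{equation*}
\Wb=\Pb(\Hb-q)\Pb'\Pb\quad\text{in }\Lc ,
\end{equation*}
and denote by $n_\pm(\lambda,\Wb)$ the number of eigenvalues of $\pm\Wb$ greater than $\lambda$.

\begin{proposition}\label{prop.eff}
The operator $\Pb'-\Pb$ is compact. There is a compact operator $\Cb$ in $\GF$ such that
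\begin{equation}\label{eff}
(\Wb u,u)_\HF=((U+\Cb)\gamma u,\gamma u)_\GF,\qquad u\in\Lc .
\end{equation}
Moreover, as $\lambda\to+0$,
\begin{equation}\label{count}
n_\pm(\lambda,\Wb)\le N_\pm(\lambda)\le n_\pm(\lambda/2,\Wb)+O(1).
\end{equation}
\end{proposition}

\begin{proof}
The first statement follows by integrating \eqref{resdiff} over the circle $|\zeta-q|=\delta$. Next, $\Qb\Sb_0\Ab^{-\frac12}\Pb=(q-\zeta)^{-1}\gamma\Pb$, and so
\begin{equation*}
\Pb(\Hb-\zeta)^{-1}\Pb=(q-\zeta)^{-1}\Pb-(q-\zeta)^{-2}(\gamma\Pb)^*(U+\Cb(\zeta))\gamma\Pb .
\end{equation*}
We multiply by $-(2\pi i)^{-1}(\zeta-q)$ and integrate over the same circle. This gives \eqref{eff} with $\Cb=(2\pi i)^{-1}\oint(\zeta-q)^{-1}\Cb(\zeta)\,d\zeta$.

Let $Z$ be $\Pb'\Pb$, considered as an operator from $\Lc$ to $\Ran\Pb'$. Then $\Wb=Z^*(\Hb-q)Z$ and $\|Z\|\le1$, so the left inequality in \eqref{count} follows from the variational principle. The operator $ZZ^*-1$ is compact in $\Ran\Pb'$. Hence the spectral subspace of $ZZ^*$ for $[\frac12,1]$ has finite codimension. For $v$ in this subspace, $u=Z^*(ZZ^*)^{-1}v$ satisfies $Zu=v$ and $\|u\|^2\le2\|v\|^2$. The variational principle now gives the right inequality.
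\end{proof}

\section{Green functions with exponential weights}\label{sec.green}

\subsection{The kernel}
Fix $R$ such that $\Sigma\subset\{|z|<R\}$, and let $\Omega=\{|z|<2R\}$. For $k\in\C$ we set
\begin{equation*}
\psi_k(z)=\Ds e^{kz}=(k-\bar z)^qe^{kz},\qquad\chi_k(z)=(k-\bar z)^{-q-1}e^{|z|^2-kz}.
\end{equation*}
We have $\psi_k\in\Lc$, and a direct calculation shows that $(\Nc-q)\overline{\chi_k}=0$ for $z\ne\bar k$.

Let $\Gamma(a,x)=\int_x^\infty t^{a-1}e^{-t}dt$ be the incomplete gamma function, continued to the Riemann surface of $\log x$. We need two of its properties, see \cite[8.4.15 and 8.11(i)]{DLMF}. For $j=0,1,\dots$,
\begin{gather}
\Gamma(-j,x)=\frac{(-1)^{j+1}}{j!}\log x+x^{-j}e_j(x),\quad\text{with }e_j\text{ entire},\label{gam1}\\
|\Gamma(-j,x)|\le C|x|^{-j-1}|e^{-x}|\quad\text{for }|x|\ge1,\ |\arg x|\le\tfrac43\pi .\label{gam2}
\end{gather}

For $|k|>4R$ and $z,w\in\Omega$, $z\ne w$, put
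\begin{equation*}
\rho=|z-w|^2,\qquad\sigma_1=(k-\bar w)(z-w),\qquad\sigma_2=(\bar k+z)(\bar z-\bar w),
\end{equation*}
and define
\begin{equation}\label{G}
G_k(z,w)=\frac{e^{z\bar w}}{\pi}\sum_{j=0}^q\binom qj\rho^j\bigl[\Gamma(-j,-\sigma_1)+\Gamma(-j,-\sigma_2)\bigr].
\end{equation}
By \eqref{gam1}, the branches enter \eqref{G} only through $\log(-\sigma_1)+\log(-\sigma_2)$. We fix this sum to be
\begin{equation}\label{branch}
\log|k(z-w)|^2+\log(1-\bar w/k)+\log(1+z/\bar k),
\end{equation}
with principal values of the logarithms. Thus $G_k$ is single-valued.

\begin{lem}\label{lem.kernel}
The kernel $G_k$ has the following properties:
\begin{gather}
(\Nc_z-q)G_k(z,w)=e^{|w|^2}\delta_w(z),\label{G1}\\
\partial_kG_k(z,w)=-\tfrac1\pi\psi_k(z)\chi_k(w),\qquad
\partial_{\bar k}G_k(z,w)=\tfrac1\pi\overline{\chi_{-k}(z)}\,\overline{\psi_{-k}(w)},\label{G2}\\
|e^{-k(z-w)}G_k(z,w)|\le C|k(z-w)|^{-d/4},\label{G3}
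\end{gather}
with $C$ independent of $k,z,w$.
\end{lem}

\begin{proof}
By the binomial formula,
\begin{equation*}
\sum_{j=0}^q\binom qj\rho^j\,\Gamma(-j,-\sigma)=-\int_{-\infty}^{\sigma}s^{-q-1}(s-\rho)^qe^s\,ds .
\end{equation*}
For $\sigma=\sigma_1$ we substitute $s=(\kappa-\bar w)(z-w)$, so that $s-\rho=(\kappa-\bar z)(z-w)$. For $\sigma=\sigma_2$ we substitute $s=(\bar\kappa+z)(\bar z-\bar w)$, so that $s-\rho=(\bar\kappa+w)(\bar z-\bar w)$. The result is
\begin{equation*}
\pi G_k(z,w)=-\int_\infty^k\psi_\kappa(z)\chi_\kappa(w)\,d\kappa+\overline{\int_\infty^k\chi_{-\kappa}(z)\psi_{-\kappa}(w)\,d\kappa}.
\end{equation*}
The contours avoid the poles and come from infinity in a direction where $e^{\kappa(z-w)}$ decays. They can be kept fixed when $z\ne w$ varies slightly. This proves \eqref{G2} and shows that $(\Nc_z-q)G_k=0$ for $z\ne w$.

The ratios $\rho/\sigma_1=(\bar z-\bar w)/(k-\bar w)$ and $\rho/\sigma_2=(z-w)/(\bar k+z)$ are smooth. Hence, by \eqref{gam1}, $G_k$ differs by a smooth function from $-\pi^{-1}e^{z\bar w}L(\rho)\log\rho$, where $L$ is a polynomial with $L(0)=1$. Since $\partial\db\log\rho=\pi\delta_w$, the difference of the two sides of \eqref{G1} is a locally integrable function. It vanishes for $z\neq w$, so \eqref{G1} holds.

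To prove \eqref{G3}, note that $|\sigma_i|$ is comparable to $|k(z-w)|$, that $|e^{\sigma_i}|$ is comparable to $|e^{k(z-w)}|$, and that $\rho\le2|\sigma_i|$, $i=1,2$. We may take $|\arg(-\sigma_1)|\le\pi$, and then \eqref{branch} gives $|\arg(-\sigma_2)|\le\frac43\pi$. By \eqref{gam2} and \eqref{gam1}, the quantity $|e^{-\sigma_i}\rho^j\Gamma(-j,-\sigma_i)|$ is at most $C|\sigma_i|^{-1}$ for $|\sigma_i|\ge1$, and at most $C(1+|\log|\sigma_i||)$ for $|\sigma_i|\le1$. Both bounds are majorized by $C|\sigma_i|^{-d/4}$.
\end{proof}

\subsection{Birman--Schwinger operators}
For $g\in\GF$ and $|k|>4R$ we set
\begin{equation*}
\Gb_kg(z)=\int G_k(z,w)g(w)e^{-|w|^2}\nu(dw),\qquad\Jb_k=1+\gamma\Gb_kU .
\end{equation*}
By \eqref{Ahl}, the integrals $\int|z-w|^{-s}\nu(dw)$ are bounded uniformly in $z$ for each $s\in(0,d)$. Hence $\Gb_k$ maps $\GF$ into the space $C_b(\Omega)$ of bounded continuous functions, and \eqref{G3} gives
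\begin{equation}\label{small}
\|e^{-kz}\Gb_ke^{kz}\|_{\GF\to C_b(\Omega)}+\|e^{-kz}\gamma\Gb_ke^{kz}\|_{\mathrm{HS}}\le C|k|^{-d/4}.
\end{equation}
By \eqref{G1}, $(\Nc-q)\Gb_kg=g\nu$ in $\Omega$. Since $g\nu\in H^{-1}(\R^2)$, we also have $\Gb_kg\in H^1_{\mathrm{loc}}(\Omega)$.

We will use the regularized determinant $\det_2(1+K)$ of a Hilbert--Schmidt operator $K$, see \cite[Ch.~9]{Simon}. It is an entire function of $K$, it is invariant under similarity, and it equals $1$ at $K=0$. Where $1+K$ is invertible,
\begin{equation}\label{ddet}
d\log{\det}_2(1+K)=\tr\bigl[((1+K)^{-1}-1)\,dK\bigr].
\end{equation}
Put $\dF(k)=\det_2\Jb_k$. By \eqref{small}, there is $k_0>4R$ such that for $|k|\ge k_0$ the operator $\Jb_k$ is invertible in $\GF$, and
\begin{equation}\label{inv}
\|e^{-kz}\Jb_k^{-1}e^{kz}\|\le2,\qquad\tfrac12\le|\dF(k)|\le2 .
\end{equation}

By \eqref{G2}, $\Gb_k$ is locally the sum of a holomorphic and an antiholomorphic function of $k$. The antiholomorphic part disappears on the following subspace. Let $\MF$ be the closure of $\gamma\Lc$ in $\GF$, and let $\MF^\perp$ be its orthogonal complement. Approximation by Taylor polynomials shows that $\gamma\Ds f\in\MF$ for every $f$ holomorphic in $\Omega$. It also shows that, for each fixed $k$, the functions $\gamma\Ds(pe^{kz})$, with $p$ a polynomial in $z$, are dense in $\MF$.

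\begin{lem}\label{lem.entire}
\emph{(1)} The restriction of $\Gb_k$ to $\MF^\perp$ extends to an entire family of operators $\MF^\perp\to C_b(\Omega)$. For all $k,k'\in\C$, the operator $\gamma(\Gb_k-\Gb_{k'})$ maps $\MF^\perp$ compactly into $\MF$.

\emph{(2)} If $g\in\MF^\perp$, then $\db^{q+1}\Gb_{-k_0}g=0$ in $\Omega\cap\{\operatorname{Re}z>R\}$.
\end{lem}

\begin{proof}
Let $g\in\MF^\perp$. Since $\gamma\psi_{-k}\in\MF$, \eqref{G2} gives $\partial_{\bar k}\Gb_kg=0$ and
\begin{equation*}
\partial_k\Gb_kg=-\tfrac1\pi\hat g(k)\psi_k,\qquad\hat g(k)=\int(k-\bar w)^{-q-1}e^{-kw}g(w)\,\nu(dw).
\end{equation*}
The function $\hat g$ is holomorphic for $|k|>R$. For $j=0,1,\dots$, the residue theorem gives
\begin{equation*}
\frac{q!}{2\pi i}\oint_{|k|=2R}k^j\hat g(k)\,dk=\int\partial_k^q(k^je^{-kw})\big|_{k=\bar w}\,g(w)\,\nu(dw)=(g,\gamma\Ds z^j)_\GF=0 .
\end{equation*}
So the Laurent series of $\hat g$ has no negative powers, and $\hat g$ is entire. By the maximum principle, $|\hat g(k)|\le C\|g\|$ locally uniformly in $k$. The formula
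\begin{equation*}
\Gb_kg=\Gb_{k_0}g-\frac1\pi\int_{k_0}^k\hat g(\kappa)\psi_\kappa\,d\kappa
\end{equation*}
now proves (1).

If $\operatorname{Re}z>R$, then $\Gb_\kappa g(z)\to0$ as $\kappa\to-\infty$, by \eqref{G3}. Hence
\begin{equation*}
\Gb_{-k_0}g(z)=-\frac1\pi\int_{-\infty}^{-k_0}\hat g(\kappa)\psi_\kappa(z)\,d\kappa .
\end{equation*}
The integrand decays exponentially, together with its derivatives in $z,\bar z$. Since $\db^{q+1}\psi_\kappa=0$, we obtain (2).
\end{proof}

\section{The splitting of a Landau level}\label{sec.split}

In Lemmas \ref{lem.rank}--\ref{lem.poly} we suppose that \emph{the cluster at $q$ is finite}, that is, $N_++N_-$ is bounded. Our aim is to deduce that $V\mu=0$.

\subsection{Reduction to a form of finite rank}
Consider the closed subspace
\begin{equation*}
\XF=\{x\in\GF:\ Ux\in\MF^\perp,\ \Jb_kx\in\MF\}.
\end{equation*}
By Lemma \ref{lem.entire}, it does not depend on $k$, and $\Jb_k:\XF\to\MF$ extends to an entire family of operators with compact differences.

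\begin{lem}\label{lem.rank}
There is an integer $r\ge0$ such that $\Jb_k:\XF\to\MF$ is a Fredholm operator of index $-r$ for all $k\in\C$. For $|k|\ge k_0$, the sesquilinear form
\begin{equation}\label{form}
(U\Jb_k^{-1}h,h')_\GF,\qquad h,h'\in\MF,
\end{equation}
has rank $r$.
\end{lem}

\begin{proof}
After decreasing $\delta$, we may suppose that $\Ran\Pb'=\Ec:=\Ker(\Hb-q)$. We first show that $\gamma\Ec\subset\XF$.

Let $u\in\Ec$ and $g=U\gamma u$, so that $(\Nc-q)u=-g\nu$. Testing this equation with elements of $\Lc$, we find that $g\in\MF^\perp$. By \eqref{lad2}, $(\bar z-\partial)\db^{q+1}u=0$ for $|z|>R$. Thus $\db^{q+1}u=e^{|z|^2}\bar b$ there, with $b$ holomorphic. Let $\phi\in C_0^\infty$ equal $1$ in $\Omega$. Then $(\Nc-q)((1-\phi)u)\in C_0^\infty$, so $(1-\phi)u$ lies in the domain of every power of $\Nc$, and $\db^{q+1}((1-\phi)u)\in\HF$. Hence $|b|^2e^{|z|^2}$ is integrable at infinity, which forces all Laurent coefficients of $b$ to vanish. Therefore $\db^{q+1}u=0$ for $|z|>R$.

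The function $h=u+\Gb_{-k_0}g$ satisfies $(\Nc-q)h=0$ in $\Omega$, so it is real analytic. By Lemma \ref{lem.entire}(2), $\db^{q+1}h$ vanishes on an open subset of $\Omega$, and hence in all of $\Omega$. By \eqref{lad2}, $h=\Ds f$ with the holomorphic function $f=(-1)^q\db^qh/q!$. Thus $\Jb_{-k_0}\gamma u=\gamma h\in\MF$, and $\gamma u\in\XF$.

Now let $\mathbf R$ be the inverse of $\Nc-q$ on $\Lc^\perp$, extended by zero on $\Lc$. The operator $\Qb\Ab\mathbf R\Qb^*$ is compact, and the equation for $u\in\Ec$ implies
\begin{equation*}
\Jb^0\gamma u=\gamma\Pb u,\qquad\Jb^0:=1+\Qb\Ab\mathbf R\Qb^*U .
\end{equation*}
Since $\Pb'-\Pb$ is compact, $\Pb\Ec$ has finite codimension in $\Lc$. Let $\XF_0\subset\XF$ be the closure of $\gamma\Ec$. The operator $\Jb^0$ has a finite-dimensional kernel and maps closed subspaces onto closed ones. Hence $\Jb^0:\XF_0\to\MF$ is Fredholm, and so is its compact perturbation $\Jb_{k_0}:\XF_0\to\MF$. It follows that $\Jb_{k_0}\XF$ has finite codimension $r$ in $\MF$.

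As $\Jb_{k_0}$ is injective, $\Jb_{k_0}:\XF\to\MF$ has index $-r$, and the same holds for all $k$. For $|k|\ge k_0$, the operator $\Jb_k$ is injective, so $\Jb_k\XF$ has codimension $r$. By the definition of $\XF$, this is precisely the set of $h$ for which \eqref{form} vanishes for all $h'$.
\end{proof}

\subsection{A lower estimate for the determinant}
For polynomials $p_1,\dots,p_r$ and $p'_1,\dots,p'_r$ in $z$, we define operators $F_k,F'_k:\C^r\to\MF$ by
\begin{equation*}
F_kc=\sum_{i=1}^rc_i\,\gamma\Ds(p_ie^{kz}),\qquad F'_kc=\sum_{i=1}^rc_i\,\gamma\Ds(p'_ie^{-kz}),
\end{equation*}
where the prime does not denote a derivative. For $|k|>k_0$ we set
\begin{equation*}
\ts(k)=(F'_k)^*U\Jb_k^{-1}F_k,\qquad\theta(k)=\det\ts(k).
\end{equation*}
If $r=0$, we put $\theta=1$. By Lemma \ref{lem.rank} and the density property stated before Lemma \ref{lem.entire}, the polynomials can be chosen so that $\theta(2k_0)\ne0$. We fix such a choice.

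The function $e^{-kz}\Ds(pe^{kz})$ is a polynomial in $k,z,\bar z$, and $|e^{kz}\overline{e^{-kz}}|=1$. Therefore \eqref{inv} gives
\begin{equation}\label{t.upper}
\|\ts(k)\|\le C|k|^{2q}.
\end{equation}

Consider the entire family of Fredholm operators of index zero
\begin{equation*}
\Jc_k:\XF\oplus\C^r\to\MF,\qquad\Jc_k(x,c)=\Jb_kx+F_kc .
\end{equation*}
Suppose that $|k|>k_0$ and $\theta(k)\ne0$. For $h\in\MF$ put
\begin{equation}\label{xieta}
\eta_kh=\ts(k)^{-1}(F'_k)^*U\Jb_k^{-1}h,\qquad\xi_kh=\Jb_k^{-1}(h-F_k\eta_kh).
\end{equation}
Then $(F'_k)^*U\xi_kh=0$. The form \eqref{form} has rank $r$ and is nondegenerate on $\Ran F_k\times\Ran F_k'$, so this equality implies $U\xi_kh\in\MF^\perp$. Thus $\xi_kh\in\XF$ and $\Jc_k(\xi_kh,\eta_kh)=h$. Consequently, $\Jc_k$ is invertible and $\Jc_k^{-1}=(\xi_k,\eta_k)$. In particular, \emph{the operators $\xi_k,\eta_k$ on $\MF$ are holomorphic in $k$}, although the separate factors in \eqref{xieta} need not be.

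\begin{lem}\label{lem.det}
There is $M$ such that $|\theta(k)|\ge|k|^{-M}$ for all sufficiently large $|k|$.
\end{lem}

\begin{proof}
The function $\Theta=\theta\,\dF$ is real analytic for $|k|>k_0$ and is not identically zero. We compute its logarithmic derivative on the set where $\Theta\ne0$, denoting $\partial_k$ by a dot. By \eqref{G2}, $\dot\Jb_k$ has rank at most one, is holomorphic in $k$, and takes values in $\MF$. The operator $(F'_k)^*$ is antiholomorphic. Hence, using \eqref{ddet},
\begin{align*}
\dot\theta/\theta&=\tr(\eta_k\dot F_k)-\tr(\eta_k\dot\Jb_k\Jb_k^{-1}F_k),\\
\dot\dF/\dF&=\tr(\Jb_k^{-1}\dot\Jb_k)-\tr\dot\Jb_k .
\end{align*}
We add these equalities and use the cyclicity of the trace:
\begin{equation*}
\dot\Theta/\Theta=\tr(\eta_k\dot F_k)+\tr(\xi_k\dot\Jb_k)-\tr\dot\Jb_k .
\end{equation*}
The right-hand side is holomorphic. Therefore
\begin{equation}\label{rank1}
\Theta\,\partial_k\partial_{\bar k}\Theta=\partial_k\Theta\,\partial_{\bar k}\Theta ,
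\end{equation}
first where $\Theta\ne0$, and then, by continuity, for all $|k|>k_0$.

Near any point we can write $\Theta(k)=\widehat\Theta(k,\bar k)$, with $\widehat\Theta(k,l)$ holomorphic in a bidisc. Identity \eqref{rank1} extends to the bidisc and says that $\partial_k\widehat\Theta/\widehat\Theta$ does not depend on $l$. Hence $\widehat\Theta(k,l)=a(k)b(l)$ with holomorphic $a,b$. So $|\Theta|$ is locally the modulus of a holomorphic function, namely of $a(k)\overline{b(\bar k)}$.

It follows that Jensen's formula applies. The mean value of $\log|\Theta|$ over the circle $|k|=e^s$ is a convex function of $s$, and its slope increases by at least one for each zero that the circle passes. By \eqref{inv} and \eqref{t.upper}, $\log|\Theta(k)|\le2qr\log|k|+C$, so the slope is bounded. Thus $\Theta$ has no zeros near infinity. There, $2qr\log|k|+C-\log|\Theta|$ is a nonnegative harmonic function, and by B\^ocher's theorem it is $O(\log|k|)$. It remains to recall that $|\dF|\le2$.
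\end{proof}

\subsection{Solutions polynomial in the parameter}

\begin{lem}\label{lem.poly}
There exist $m\ge0$ and functions $a_0,\dots,a_m\in C_b(\Omega)\cap H^1_{\mathrm{loc}}(\Omega)$, $a_m\not\equiv0$, such that for every $k\in\C$ the function $u=e^{kz}\sum_{j=0}^mk^ja_j(z)$ satisfies
\begin{equation}\label{eq}
(\Nc-q)u+uV\mu=0\quad\text{in }\Omega .
\end{equation}
\end{lem}

\begin{proof}
Take a polynomial $p_0$ outside the linear span of $p_1,\dots,p_r$. The family $\Jc_k$ is invertible at $k=2k_0$. By the analytic Fredholm theorem,
\begin{equation*}
(x_k,c(k))=\Jc_k^{-1}\gamma\Ds(p_0e^{kz})
\end{equation*}
is meromorphic in the whole plane. Since $Ux_k\in\MF^\perp$, Lemma \ref{lem.entire} shows that
\begin{equation*}
u_k=\Ds\Bigl(\bigl(p_0-\textstyle\sum_ic_i(k)p_i\bigr)e^{kz}\Bigr)-\Gb_kUx_k
\end{equation*}
is a meromorphic function on $\C$ with values in $C_b(\Omega)$.

Let $|k|$ be large. By the definition of $\Jc_k$, we have $\gamma u_k=x_k$. Hence $u_k\in H^1_{\mathrm{loc}}(\Omega)$ solves \eqref{eq}. Also, $u_k\not\equiv0$. Indeed, otherwise $x_k=0$, and \eqref{lad1} would give $p_0=\sum c_i(k)p_i$.

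By \eqref{t.upper} and Lemma \ref{lem.det}, $\|\ts(k)^{-1}\|$ grows at most polynomially as $k\to\infty$. By \eqref{xieta} and \eqref{inv}, the same is true for $|c(k)|$ and $\|e^{-kz}x_k\|_\GF$. By \eqref{small}, it is then true for the norm of $e^{-kz}u_k$ in $C_b(\Omega)$.

Thus the meromorphic function $e^{-kz}u_k$ has finitely many poles and polynomial growth. After multiplication by a scalar polynomial it becomes entire, and by Liouville's theorem it is then a nonzero polynomial $\sum k^ja_j$. The coefficients are linear combinations of its values at finitely many large $k$, so they belong to $H^1_{\mathrm{loc}}(\Omega)$. Finally, \eqref{eq}, divided by $e^{kz}$, is a polynomial identity in $k$, and therefore holds for all $k$.
\end{proof}

We can now answer question (A).

\begin{thm}\label{thm.split}
Let $V\mu$ be a nonzero real measure with compact support satisfying \eqref{Ahl}. Then for every $q=0,1,\dots$, each punctured neighborhood of the $q$-th Landau level contains infinitely many eigenvalues of $\Hb$.
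\end{thm}

\begin{proof}
Suppose that the cluster at some $q$ is finite, and take the functions $a_j$ from Lemma \ref{lem.poly}. We have $e^{-kz}\Nc e^{kz}=\Nc-k\db$. Comparing the powers of $k$ in \eqref{eq}, we obtain $\db a_m=0$ and, with $a_{-1}=0$,
\begin{equation}\label{chain}
(\Nc-q)a_j+a_jV\mu=\db a_{j-1},\qquad j=0,\dots,m .
\end{equation}
Thus $a_m$ is holomorphic, its zeros are isolated, and the open set $\Omega'=\Omega\setminus\{a_m=0\}$ is connected. The equation with $j=m$ shows that in $\Omega'$
\begin{equation*}
V\mu=v\,dX,\qquad v=q+a_m^{-1}\db a_{m-1}\in L_{2,\mathrm{loc}}(\Omega').
\end{equation*}

We claim that $v$ is real analytic in $\Omega'$. This is clear if $m=0$. For $m\ge1$, we substitute $v$ into the remaining equations \eqref{chain} and obtain the closed system
\begin{equation}\label{system}
\tfrac14\Delta a_j=\bar z\,\db a_j+a_m^{-1}a_j\,\db a_{m-1}-\db a_{j-1},\qquad j=0,\dots,m-1 .
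\end{equation}
The functions $a_j$ are bounded, so the right-hand sides are in $L_{2,\mathrm{loc}}(\Omega')$, and $a_j\in H^2_{\mathrm{loc}}(\Omega')$. Then the right-hand sides are locally in $L_p$ for every $p<\infty$, which gives $a_j\in C^{1,\alpha}$ locally, $0<\alpha<1$. The Schauder estimates give $a_j\in C^{2,\alpha}$ locally. By the theorem of C.~Morrey \cite{Morrey}, such solutions of a system $\Delta a=\Phi(X,a,\nabla a)$ with real analytic $\Phi$ are real analytic. This applies to the real and imaginary parts of \eqref{system} and proves the claim.

The function $v$ vanishes for $R<|z|<2R$, and therefore everywhere in $\Omega'$. So $V\mu$ is concentrated on a countable set. By \eqref{Ahl} it has no atoms. Hence $V\mu=0$, contrary to the assumption.
\end{proof}

\begin{rem}
The absence of atoms in the last step matches Luecking's theorem \cite{Lue}, where finite sums of point masses are exactly the measures generating Toeplitz operators of finite rank.
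\end{rem}

\section{Eigenvalue asymptotics on the two sides of a level}\label{sec.as}

For a compact set $L\subset\C$ of positive logarithmic capacity $\Cp L$, let $\omega_L$ be its equilibrium measure. Let $g_L$ be the Green function of its exterior with pole at infinity, extended to a nonnegative subharmonic function in $\C$. Thus
\begin{equation*}
g_L(z)=\int\log|z-w|\,\omega_L(dw)-\log\Cp L .
\end{equation*}
If $L$ is a finite union of closed discs, then $g_L$ is continuous and vanishes on $L$. The capacity of an open set is the supremum of the capacities of its compact subsets. We refer to \cite{Ransford} for these notions.

Recall that $\Sigma_\pm=\supp(V_\pm\mu)$. We denote by $\Oc_\pm$ the open set of points having a neighborhood in which $\pm V\mu\ge c\,dX$ for some $c>0$. Then $\Oc_\pm\subset\Sigma_\pm\setminus\Sigma_\mp$. For a continuous potential, $\Oc_\pm=\{\pm V>0\}$.

\subsection{Polynomials separating the supports}
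The next lemma is a construction of Bernstein--Walsh type.

\begin{lem}\label{lem.sep}
Let $K$ be a finite union of pairwise disjoint closed discs, and let $S$ be a finite union of closed discs, $K\cap S=\varnothing$. Let $\alpha=\omega_{K\cup S}(K)$ and $0<\varepsilon<\alpha$. Then there is $c>0$ with the following property. For all large $n$ there is a linear space $\Pc_n$ of polynomials of degree at most $n$ such that $\dim\Pc_n\ge(\alpha-\varepsilon)n$ and
\begin{equation}\label{sep}
\max_S|f|\le e^{-cn}\max_K|f|,\qquad f\in\Pc_n .
\end{equation}
\end{lem}

\begin{proof}
We may suppose that $S\neq\varnothing$. Let $\omega_1,\omega_2$ be the restrictions of $\omega_{K\cup S}$ to $K$ and $S$, and put $y_i(z)=\int\log|z-w|\,\omega_i(dw)$. The sum $y_1+y_2$ is continuous and is constant on $K\cup S$. Both terms are upper semicontinuous, so both are continuous.

Choose monic polynomials $b_n$ of degree $[(1-\alpha)n]$, with zeros in $S$, whose zero counting measures, divided by $n$, converge weakly to $\omega_2$. Then $n^{-1}\log|b_n|\to y_2$ uniformly on $K$. For each $N$, the integrals of $\max(\log|z-w|,-N)$ against these measures converge uniformly in $z\in S$. Letting $N\to\infty$ and using Dini's theorem, we get $n^{-1}\log|b_n|\le y_2+o(1)$ uniformly on $S$.

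Let $\Pc_n$ consist of the products $b_nh$ with $\deg h\le(\alpha-\varepsilon)n$. For $h\ne0$, the function
\begin{equation*}
n^{-1}\log|h|-y_1+\varepsilon g_K
\end{equation*}
is subharmonic outside $K$ and is bounded above near infinity. So it does not exceed its maximum over $K$. Since $-y_1=y_2+\mathrm{const}$ on $K\cup S$, we obtain
\begin{equation*}
\max_S\bigl(n^{-1}\log|h|+y_2\bigr)\le\max_K\bigl(n^{-1}\log|h|+y_2\bigr)-\varepsilon\min_Sg_K .
\end{equation*}
The complement of $K$ is connected, so $\min_Sg_K>0$. Together with the properties of $b_n$, this gives \eqref{sep}.
\end{proof}

The same spaces give a lower estimate on one side of the level and an upper estimate on the other. All limits below are taken as $\lambda\to+0$, and $\varphi$ is the function in \eqref{RW}.

\begin{lem}\label{lem.bounds}
We always have $\limsup N_\pm/\varphi\le1$. If $K,S,\alpha$ are as in Lemma \ref{lem.sep}, $K\subset\Oc_+$, and $\Sigma_-$ lies in the interior of $S$, then
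\begin{equation}\label{bounds}
\liminf N_+/\varphi\ge\alpha,\qquad\limsup N_-/\varphi\le1-\alpha .
\end{equation}
The same is true with the signs interchanged.
\end{lem}

\begin{proof}
By \eqref{count}, we may replace $N_\pm$ by $n_\pm(\cdot,\Wb)$. Since $\varphi(C^n/n!)\sim n$ for every $C>0$, it suffices to estimate these functions at points of the form $C^n/n!$. Put $\vb_\pm[u]=\int V_\pm|u|^2e^{-|z|^2}d\mu$. The operator $\Cb$ in \eqref{eff} is compact. Hence, on a fixed subspace $\Lc'\subset\Lc$ of finite codimension,
\begin{equation}\label{two}
\tfrac12\vb_+[u]-\tfrac32\vb_-[u]\le(\Wb u,u)_\HF\le\tfrac32\vb_+[u]-\tfrac12\vb_-[u].
\end{equation}

Let $\Lc_n$ be the space of those $u=\Ds f\in\Lc$ for which $f=O(z^{n+1})$ at the origin. It has codimension $n+1$ and is orthogonal to $\Ds z^j$, $j\le n$. Since $\|z^j\|^2_\HF=\pi j!$, the Cauchy inequalities give
\begin{equation}\label{tail}
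\|\gamma u\|_\GF^2\le C^n(n!)^{-1}\|u\|^2_\HF,\qquad u\in\Lc_n .
\end{equation}
This proves the first statement.

Now let $u=\Ds f$, $f\in\Pc_n$. We have
\begin{equation*}
\vb_-[u]\le C\max_S|f|^2,\qquad\vb_+[u]\ge c\max_K|f|^2,\qquad\|u\|_\HF^2\le C^nn!\max_K|f|^2 .
\end{equation*}
The first estimate follows from the Cauchy inequalities. For the second, note that $V\mu\ge c\,dX$ in a neighborhood of $K$, and use \eqref{lad1} and the interior estimates for the elliptic equation $(\Nc-q)u=0$. The third holds because, by the inequality $|f|\le e^{ng_K}\max_K|f|$, the coefficients of $f$ are bounded by $C^n\max_K|f|$. By \eqref{sep}, for large $n$,
\begin{equation}\label{dom}
\vb_-[u]\le\tfrac1{12}\vb_+[u],\qquad\vb_+[u]\ge C^{-n}(n!)^{-1}\|u\|_\HF^2,\qquad u\in\Ds\Pc_n .
\end{equation}
By \eqref{two}, $(\Wb u,u)_\HF\ge\frac38\vb_+[u]$ on $\Lc'\cap\Ds\Pc_n$. This subspace has dimension at least $(\alpha-\varepsilon)n-O(1)$. Since $\varepsilon$ is arbitrary, the first inequality in \eqref{bounds} follows.

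Next let $u=u_1+u_2\in\Lc'$, where $u_1\in\Ds\Pc_n$, $u_2\in\Lc_n$. By \eqref{two}, \eqref{dom} and \eqref{tail},
\begin{equation*}
(\Wb u,u)_\HF\ge\tfrac14\vb_+[u_1]-3\vb_-[u_1]-3\|\gamma u_2\|_\GF^2\ge-3C^n(n!)^{-1}\|u\|_\HF^2 .
\end{equation*}
Such $u$ form a subspace of codimension at most $(1-\alpha+\varepsilon)n+O(1)$ in $\Lc$. This gives the second inequality in \eqref{bounds}. The estimate \eqref{two} is symmetric in the two signs, so the last statement follows in the same way.
\end{proof}

\subsection{The asymptotic formula}
If $V\mu\ne0$, then $\nu$ has finite logarithmic energy, so $\Cp\Sigma>0$ and the measure $\omega=\omega_\Sigma$ is defined.

\begin{thm}\label{thm.as}
Let $V\mu$ be as in Theorem \ref{thm.split}, and suppose that
\begin{equation}\label{cap}
\Cp(\Oc_+\cup\Oc_-)=\Cp\Sigma .
\end{equation}
Then, for every Landau level,
\begin{equation}\label{main.bounds}
1-\omega(\Sigma_\mp)\le\liminf_{\lambda\to+0}\frac{N_\pm(\lambda)}{\varphi(\lambda)}\le\limsup_{\lambda\to+0}\frac{N_\pm(\lambda)}{\varphi(\lambda)}\le\omega(\Sigma_\pm).
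\end{equation}
In particular, if $\omega(\Sigma_+\cap\Sigma_-)=0$, then
\begin{equation}\label{main.as}
N_\pm(\lambda)=\bigl(\omega(\Sigma_\pm)+o(1)\bigr)\frac{|\log\lambda|}{\log|\log\lambda|},\qquad\lambda\to+0 .
\end{equation}
\end{thm}

\begin{proof}
By the Vitali theorem, $\Oc=\Oc_+\cup\Oc_-$ is covered, up to a set of zero area, by a sequence of disjoint closed discs contained in $\Oc$. Let $K_j$ be the union of the first $j$ of them. The functions $g_{K_j}$ decrease to a subharmonic function $g\ge0$, with $g(z)=\log|z|-\log\lim\Cp K_j+o(1)$ at infinity. It vanishes almost everywhere in $\Oc$, and so everywhere in $\Oc$ by the mean value inequality. By the maximum principle, $g\le g_L$ for every compact $L\subset\Oc$ of positive capacity. Comparing these functions at infinity and using \eqref{cap}, we get $\Cp K_j\to\Cp\Sigma$.

Each of our discs lies either in $\Oc_+$ or in $\Oc_-$. Put $K_j^+=K_j\cap\Oc_+$. Let $S_j$ be a finite union of closed discs which contains $\Sigma_-$ in its interior, lies in the $1/j$-neighborhood of $\Sigma_-$, and does not meet $K_j^+$. The set $L_j=K_j^+\cup S_j$ contains $K_j$ and lies in the $1/j$-neighborhood of $\Sigma$.

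Every weak limit point of the measures $\omega_{L_j}$ is therefore a probability measure on $\Sigma$. By lower semicontinuity, its logarithmic energy is at most $-\log\Cp\Sigma$. Hence it coincides with $\omega$, and $\omega_{L_j}\to\omega$ weakly. It follows that $\limsup_j\omega_{L_j}(S_j)\le\omega(\Sigma_-)$, that is,
\begin{equation*}
\liminf_{j\to\infty}\omega_{L_j}(K_j^+)\ge1-\omega(\Sigma_-).
\end{equation*}
Lemma \ref{lem.bounds} now gives $\liminf N_+/\varphi\ge1-\omega(\Sigma_-)$ and $\limsup N_-/\varphi\le\omega(\Sigma_-)$. If all $K_j^+$ are empty, then $\omega(\Sigma_-)=1$, and the first statement of the lemma suffices. Interchanging the signs, we obtain \eqref{main.bounds}. Finally, $\omega(\Sigma_+)+\omega(\Sigma_-)=1+\omega(\Sigma_+\cap\Sigma_-)$, which gives \eqref{main.as}.
\end{proof}

\subsection{Some special cases}
Condition \eqref{cap} holds if $\Oc$ contains finitely many Lipschitz domains whose closures cover $\Sigma$. Indeed, such a domain is not thin at any of its boundary points, so the function $g$ in the last proof vanishes on all of $\Sigma$.

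\begin{exa}
Let $V$ be a bounded potential supported in a closed disc. Suppose that $V$ is continuous and positive in an open sector of this disc with angle $\beta\in(0,2\pi)$, and is continuous and negative in the complementary open sector. Here $\omega$ is the normalized arc length on the circle, and $\Sigma_+\cap\Sigma_-$ consists of two radii. By Theorem \ref{thm.as},
\begin{equation*}
N_+(\lambda)\sim\frac\beta{2\pi}\,\varphi(\lambda),\qquad N_-(\lambda)\sim\Bigl(1-\frac\beta{2\pi}\Bigr)\varphi(\lambda),
\end{equation*}
however small one part of the potential is compared with the other.
\end{exa}

\begin{exa}\label{exa.rings}
The bounds \eqref{main.bounds} can both be attained for one potential. Let $v_j\in C_0^\infty$, $0\le v_j\le1$, be positive exactly in the annulus $1-\frac1j<|z|<1-\frac1{j+1}$. Let
\begin{equation*}
V=\sum_{j\ge1}(-1)^jt_jv_j,\qquad t_j>0,\quad\sum t_j<\delta .
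\end{equation*}
For the $j$-th partial sum, Theorem \ref{thm.as} shows that $N_+/\varphi$ tends to $1$ if $j$ is even and to $0$ if $j$ is odd. Having chosen $t_1,\dots,t_j$, we take $\lambda_j<1/j$ such that $N_+(\lambda_j)/\varphi(\lambda_j)$ is within $1/j$ of this limit and $q+\lambda_j$ is not an eigenvalue. The number of eigenvalues in $(q+\lambda_j,q+\delta)$ does not change under perturbations of sufficiently small norm. So, if each $t_j$ is small enough compared with the preceding choices, we obtain $V\in C_0^\infty$ with
\begin{equation*}
\liminf N_+/\varphi=0,\qquad\limsup N_+/\varphi=1 .
\end{equation*}
Condition \eqref{cap} holds for this potential, and $\omega(\Sigma_+)=\omega(\Sigma_-)=1$.
\end{exa}

\end{document}
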